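\documentclass{amsart}
\usepackage{amssymb}
\newcommand\C{\mathbb C}
\newcommand\Q{\mathbb Q}
\newcommand\Z{\mathbb Z}
\newcommand\calM{\mathcal M}
\newcommand\calN{\mathcal N}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Li}{\operatorname{Li}}
\newcommand{\Hom}{\operatorname{Hom}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title[Rational flattenings and the Cheeger--Simons problem]{Rational flattenings and the Cheeger--Simons simplex problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that there are spherical tetrahedra whose dihedral angles are rational multiples of $\pi$ and whose volume is not a rational multiple of $\pi^2$. This answers a question of Cheeger and Simons. In a non-trivial family with one varying angle, almost every rational angle gives such a tetrahedron. The same argument shows that almost all $n$-tuples of values of the Lobachevsky function at rational angles are linearly independent over $\Q$. The proof uses functions that resemble Neumann's flattenings, with rational parameters in place of integer ones.
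\end{abstract}
\maketitle

\section{Introduction}

Simplices are called rational in more than one sense, and spherical volume has more than one normalization. We take curvature $\pm1$, so that $S^3$ has volume $2\pi^2$, and use the following terms.

\begin{definition}
A spherical or hyperbolic simplex is \emph{rational} if all its dihedral angles lie in $\pi\Q$. A property holds for \emph{almost all} rational numbers in a bounded interval if the number of exceptions with denominator at most $Q$ is $o(Q^2)$.
\end{definition}

(The number of all such fractions grows like a positive multiple of $Q^2$.)

A rational spherical triangle has area in $\pi\Q$. In their study of secondary classes of flat bundles, Cheeger and Simons \cite{CS} asked whether a rational tetrahedron in $S^3$ must have volume in $\pi^2\Q$. It does for the chambers of finite reflection groups and for some other special families \cite{KR}. A negative answer has long been expected, and Dupont and Sah \cite{DS} relate the question to scissors congruence. To our knowledge it has remained open.

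The hyperbolic counterpart concerns the Lobachevsky function
\[
\Lambda(\theta)=-\int_0^\theta\log|2\sin u|\,du .
\]
Milnor \cite{M1} conjectured that for $q\ge3$ the numbers $\Lambda(\pi j/q)$, $j\in\Z$, span a $\Q$-vector space of dimension $\varphi(q)/2$. Calegari, Dimitrov and Tang \cite{CDT} proved that $1$, $\pi^2$ and $\sqrt3\,\Lambda(\pi/3)$ are linearly independent over $\Q$. Lai and Li \cite{LL} gave a lower bound of order $\log q$ for the dimension of the corresponding space of Hurwitz zeta values. The passage from those values to $\Lambda$ has cyclotomic coefficients, so their bound does not carry over. We know of no earlier proof that Milnor's dimension is ever greater than $1$.

\medskip
Here we answer the question of Cheeger and Simons. Fix five dihedral angles of a spherical tetrahedron in $\pi\Q$ and let the sixth, $\theta$, vary. Suppose the length of the edge carrying $\theta$ is not constant. Our main result (Theorem \ref{tetra}) is that
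\[
\vol\notin\pi^2\Q\qquad\text{for almost all rational }\theta/\pi .
\]
Any finite-dimensional $\Q$-subspace of $\C$ may replace $\pi^2\Q$, and the result also holds for compact hyperbolic tetrahedra. An example is the family with Coxeter symbol $[p,3,3]$ and rational $p$.

For the Lobachevsky function we show that, for each $n$, almost all $n$-tuples of values at rational angles are linearly independent over $\Q$. Moreover, for each $d$ and $\epsilon>0$, Milnor's dimension exceeds $d$ for all but $O(Q^\epsilon)$ of the integers $q\le Q$ (Theorem \ref{lob}). These are counting results. They do not name a particular tetrahedron with irrational volume, and Milnor's conjecture itself remains open.

The proof plays the roughly $Q^2$ roots of unity of order at most $Q$ against their degrees, which are at most $Q$. The obstacle is that the derivative of volume is an edge length, a logarithm over which we have no control. We remove it by a correction that resembles a change of flattening. We first work with several functions at once, and return to a single function in the last section.

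\medskip\noindent{\bf Acknowledgements.} A similar construction appears in Neumann's paper \cite{N}, where the dilogarithm is lifted to flattened simplices and changes by a multiple of a logarithm when the flattening changes. The interpolation determinant is Laurent's method \cite{La}. Lemma \ref{zero} is a form of Shidlovsky's lemma at several points, as in \cite{BB,F}. Passing to a subobject of extremal slope is the Harder--Narasimhan device used in \cite{FW}. Comparing a number of points with their degrees follows the pattern of the Schneider--Lang theorem.

\section{The preliminary version of the main theorem}

Throughout, $x$ is a real variable and
\[
t=e^{2\pi ix},\qquad \partial=\frac1{2\pi i}\frac d{dx}=t\frac d{dt}.
\]
Analytic functions of $x$ may take complex values. A function analytic on a compact interval is understood to be analytic on a neighbourhood of it.

\begin{definition}
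An analytic function $f$ on an interval has \emph{weight} $r\ge1$ if
\[
h=\partial^rf/(r-1)!
\]
is algebraic over $\Q(t)$. We then put $\omega(f)=h\,dt/t$.

Let $f_1,\dots,f_s$ have weight $r$ on the same interval. The $\omega(f_i)$ are meromorphic differentials on the compact Riemann surface of $\C(t,h_1,\dots,h_s)$. We call the $f_i$ \emph{independent} if every non-trivial complex linear combination of the $\omega(f_i)$ has a non-zero residue at some point where $t\ne0,\infty$. If this holds with $s=1$ we call $f_1$ \emph{non-degenerate}.
\end{definition}

Passing to a branched cover multiplies residues by positive integers, so the condition may be tested on any larger surface. For example, $f=\Lambda(\pi x)$ on $(0,1)$ has
\begin{equation}\label{lambda}
\partial^2f=\frac i4\cdot\frac{t+1}{t-1},
\end{equation}
so it is non-degenerate of weight $2$. The function $\pi^2x^2$ also has weight $2$, but is degenerate.

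\begin{lemma}\label{dilate}
Let $f$ be non-degenerate and let $s\ge1$. There is a number $p_0$ such that, for any distinct primes $p_1,\dots,p_s>p_0$ and any integers $n_1,\dots,n_s$, the functions $f_i(x)=f(p_ix-n_i)$ are independent on any interval where all are defined.
\end{lemma}

\begin{proof}
Let $S$ be the Riemann surface of $\C(t,h)$. Call its coordinate $\tau$ in place of $t$, and let $e_0$ be its degree over the $\tau$-sphere. Let $\Sigma\subset\C^*$ be the finite set of points over which $\omega(f)$ has a pole. Choose $\tau_1\in\Sigma$ over which it has a non-zero residue. Put $p_0=e_0+s|\Sigma|$.

Up to a non-zero constant, $\omega(f_i)$ is the pull-back of $\omega(f)$ to the fibre product of $S$ with $\tau=t^{p_i}$. This fibre product is irreducible, since $p_i$ is prime to $e_0$. So over each of the $p_i$ solutions $t_1$ of $t_1^{p_i}=\tau_1$ there is a point where $\omega(f_i)$ has a non-zero residue.

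For $j\ne i$, the form $\omega(f_j)$ is holomorphic over $t_1$ unless $t_1^{p_j}\in\Sigma$. Each pair $(j,\sigma)$ with $\sigma\in\Sigma$ excludes at most one $t_1$, because the quotient of two such would have order dividing both $p_i$ and $p_j$. Hence at some point over $\C^*$ the form $\omega(f_i)$ has a non-zero residue and all the others are holomorphic.
\end{proof}

Our result in its first form reads as follows.

\begin{theorem}\label{count}
Let $f_1,\dots,f_s$ be independent functions of weight $r$ on a compact interval $J$, and let $1\le d\le s$. Consider the rational numbers $a\in J$ for which $f_1(a),\dots,f_s(a)$ span a space of dimension at most $d$ over $\Q(e^{2\pi ia})$. The number of these with denominator at most $Q$ is
\[
O\bigl(Q^{1+3(d+2)/(s+1-d)}\bigr).
\]
\end{theorem}

The proof occupies the next four sections. By subdividing $J$ we may assume that it has length less than $1$, and that there are $t_0\in\C$ and $\varrho>0$ with the following properties. The image of $J$ lies in the disc $|t-t_0|\le\varrho$. Also $x$ and the $f_i$ extend to holomorphic functions of $t$ near the disc $|t-t_0|\le4\varrho$.

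The letter $C$ will denote positive constants that depend only on the $f_i$, $J$, $r$ and $d$.

\section{Flattenings with rational parameters}

For $a\in J\cap\Q$ define
\[
Z_a=2\pi i(a-x),\qquad Y_{i,a}=\sum_{m=0}^{r-1}\frac{Z_a^m}{m!}\,\partial^mf_i .
\]
The derivative of the sum telescopes, so
\begin{equation}\label{ode}
\partial Z_a=-1,\qquad \partial Y_{i,a}=Z_a^{r-1}h_i,\qquad Z_a(a)=0,\qquad Y_{i,a}(a)=f_i(a).
\end{equation}
Thus $Y_{i,a}$ has the same value at $a$ as $f_i$, but the numbers $\partial^mf_i(a)$ with $0<m<r$ do not occur in its Taylor series there. The price is a dependence on $a$. This dependence is polynomial, of degree $1$ for $Z_a$ and at most $r-1$ for $Y_{i,a}$.

For $f=\Li_2(t)$ these functions can be written in the notation of \cite{N}. A flattening there has log-parameters $w_0=\log t+p\pi i$ and $w_1=-\log(1-t)+q\pi i$, with $p,q\in\Z$, and a lifted Rogers dilogarithm $R(t;p,q)$. Take $q=0$ and allow the rational value $p=-2a$. Then $w_0$ vanishes at $x=a$, and
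\[
Z_a=-w_0,\qquad Y_a=R(t;p,0)-\tfrac12w_0w_1+\tfrac{\pi^2}6 .
\]

\begin{lemma}\label{algind}
For each $a$, the functions $Z_a,Y_{1,a},\dots,Y_{s,a}$ are algebraically independent over $E=\C(t,h_1,\dots,h_s)$.
\end{lemma}

\begin{proof}
We use Ostrowski's theorem \cite{O}. Let $K\supset\C$ be a field of meromorphic functions on a domain, closed under differentiation. The theorem says that if functions with derivatives in $K$ are algebraically dependent over $K$, then some non-trivial linear combination of them with constant coefficients lies in $K$.

Since $\log t$ is not algebraic, $Z_a$ is transcendental over $E$. Take $K=E(Z_a)$, and suppose a non-trivial combination $g=\sum\lambda_iY_{i,a}$ lies in $K$. Then $dg=Z_a^{r-1}\omega$, where $\omega=\sum\lambda_i\omega(f_i)$. Choose a point over some $t_1\in\C^*$ at which $\omega$ has a non-zero residue.

For any $\gamma\in\C$, Laurent expansion at this point extends from $E$ to $K$ by
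\[
Z_a\mapsto\gamma-\log(t/t_1),
\]
and the extension commutes with $d$. So $(\gamma-\log(t/t_1))^{r-1}\omega$ has zero residue for every $\gamma$. But this residue is a polynomial in $\gamma$ whose leading coefficient is the residue of $\omega$, a contradiction.
\end{proof}

We also need Eisenstein's bounds for Taylor coefficients, uniformly in $a$. Let $L=\Q(t,h_1,\dots,h_s)$ and $e=[L:\Q(t)]$. Choose $y\in\Z[t,h_1,\dots,h_s]$ that generates $L$ over $\Q(t)$ and whose monic minimal polynomial $\Phi(t,y)$ has coefficients in $\Z[t]$. Choose a non-zero $\Delta\in\Z[t]$ with
\[
\Psi:=\Delta/\Phi_y\in\Z[t,y],\qquad \Delta h_i\in\Z[t,y]\quad(1\le i\le s).
\]
Write $\alpha=e^{2\pi ia}$ and $\kappa=\Delta(\alpha)$. We discard the finitely many $a$ with $\kappa=0$. The local coordinate $u$ at $a$ is defined by
\[
t=\alpha+\kappa^2u .
\]
Let $y_0$ be the value of $y$ at $x=a$ and put $K_a=\Q(\alpha,y_0)$. The degree of $K_a$ is at most $e$ times the denominator of $a$.

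Let $d_j=\operatorname{lcm}(1,\dots,j)$ and $d_0=1$, so that $d_j\le3^j$ by \cite{H}. Say that $\sum\gamma_ju^j\in K_a[[u]]$ has \emph{level} $m$ if every $d_j^m\gamma_j$ is an algebraic integer. Levels add under multiplication, and integration from $0$ raises the level by $1$.

\begin{lemma}\label{eis}
As series in $u$, the functions $t$ and $y$ have level $0$, the function $Z_a$ has level $1$, and $Y_{i,a}-f_i(a)$ has level $r$. In each of these series, all conjugates of the coefficient of $u^j$ have absolute value at most $C^{j+1}$.
\end{lemma}

\begin{proof}
The numbers $\alpha^{\pm1}$, $y_0$ and $\kappa$ are algebraic integers whose conjugates are bounded independently of $a$. Put $y=y_0+\kappa w$. Expand $\Phi(\alpha+\kappa^2u,y_0+\kappa w)=0$ and multiply by $\Psi(\alpha,y_0)/\kappa^2$. This gives
\[
w=\beta u+H(u,w),
\]
where $H$ is a polynomial with no terms of degree less than $2$. Here $\beta$ and the coefficients of $H$ are fixed integer polynomials in $\alpha$ and $y_0$. Solving recursively shows that $w$ has level $0$. All its conjugates are majorized by the convergent solution of a single equation of the same form with positive coefficients. This proves the claims for $y$.

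Next, $\Delta(t)=\kappa(1+\kappa u\,b(u))$, where the coefficients of the polynomial $b$ are fixed integer polynomials in $\alpha$. So $\Delta(t)^{-1}dt/du$ has level $0$ and satisfies a bound of the required form. The same is then true of $h_i\,dt/du$, and it is clear for $t^{\pm1}$. The rest follows from
\[
Z_a=-\int_\alpha^t\frac{dt}t,\qquad Y_{i,a}-f_i(a)=\int_\alpha^tZ_a^{r-1}h_i\,\frac{dt}t.\qedhere
\]
\end{proof}

\section{Definition of the jet map}

Fix $Q$. Let $X$ be the set of $a$ counted in Theorem \ref{count}, apart from those discarded, and let $M=|X|$. Then $M\le Q^2$, and we may assume $M\ge1$.

Extend $\partial$ to the polynomial ring $L[Z,Y_1,\dots,Y_s]$ by $\partial Z=-1$ and $\partial Y_i=Z^{r-1}h_i$. For $P$ in this ring let $P_a$ be the function obtained by substituting $Z_a$ and the $Y_{i,a}$. The map $P\mapsto P_a$ commutes with $\partial$ by \eqref{ode}, and is injective by Lemma \ref{algind}.

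For an integer $k\ge1$ consider the monomials
\[
y^mZ^{b_0}Y_1^{b_1}\cdots Y_s^{b_s},\qquad 0\le m<e,\quad b_0+r(b_1+\dots+b_s)\le k.
\]
Their number $N$ is at least $k^{s+1}/C$. We take the least $k$ for which $N\ge eQ^3(k+1)^d$. Then
\begin{equation}\label{k}
k\le CQ^{3/(s+1-d)}.
\end{equation}
From now on the letter $c$ denotes constants that may also depend on $Q$ and on the choices made below. They never depend on the integer $n$ that will tend to infinity. Until the end of Sect.~\ref{proof} the same applies to the constants implied by $O(\cdot)$.

Let $\calM$ be the span of the monomials over $\Q(t)$, and $\calM_0$ their span over $\Q[t]$. The \emph{degree} of an element of $\calM_0$ is the largest degree of its coordinates. The operator $D=\Delta\partial$ maps $\calM_0$ to itself and raises degrees by at most $c$.

By a \emph{submodule} we mean a non-zero $\Q(t)$-subspace $\calN\subset\calM$ stable under $\partial$. Then $\calN_0=\calN\cap\calM_0$ is a free $\Q[t]$-module of rank $\dim\calN$, and it is stable under $D$.

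\begin{definition}
For $P\in\calM_0$ let $T_jP\in\C^X$ be the vector whose $a$-coordinate is the coefficient of $u^j$ in $P_a$. The \emph{jet map} of order $n$ is $T^{(n)}=(T_0,\dots,T_{n-1})$. For a submodule $\calN$ put
\[
W(\calN)=T_0\calN_0,\qquad \rho(\calN)=\dim_\Q W(\calN).
\]
\end{definition}

The hypothesis on the values $f_i(a)$ enters only through the next lemma.

\begin{lemma}\label{rho}
Every submodule has $\rho(\calN)\le eMQ(k+1)^d\le N$.
\end{lemma}

\begin{proof}
The $a$-coordinate of $T_0P$ is a polynomial of degree at most $k$ in the numbers $f_i(a)$, with coefficients in $K_a$. These numbers span a space of dimension at most $d$ over $K_a$. So the coordinate lies in a fixed $K_a$-space of dimension at most $(k+1)^d$. Now use $[K_a:\Q]\le eQ$ and $M\le Q^2$.
\end{proof}

\section{Consequences of the differential equations}

Let $t$ act on $\C^X$ by multiplying the $a$-coordinate by $\alpha$. Then $W(\calN)$ is a $\Q[t]$-module of finite dimension over $\Q$. Any polynomial in $\Q[t]$ that vanishes at none of the $\alpha$ therefore acts invertibly on it.

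\begin{lemma}\label{onto}
Let $\calN$ be a submodule.
\begin{enumerate}
\item The jet map $T^{(n)}$ maps $\calN_0$ onto $W(\calN)^n$.
\item The $M$ coordinate functions $\pi_a\colon W(\calN)\to\C$ are linearly independent over $\C$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $P\in\calN_0$, induction on $j$ shows that $(t\Delta)^j(d/dt)^jP\in\calN_0$. Since $t\Delta$ acts invertibly on $W(\calN)$, it follows that $T_jP\in W(\calN)$.

Let $\Pi$ be the product of the distinct cyclotomic polynomials that vanish at some $\alpha$ with $a\in X$. Then $T_i(\Pi^jP)=0$ for $i<j$, while
\[
T_j(\Pi^jP)=(\Pi'\Delta^2)^j\,T_0P .
\]
As $\Pi'\Delta^2$ acts invertibly, this proves (1).

If $0\ne P\in\calN_0$ then $P_a\ne0$, so $\pi_a(T_jP)\ne0$ for some $j$. Thus each $\pi_a$ is a non-zero element of $\Hom_\Q(W(\calN),\C)$. It is an eigenvector for $t$ with eigenvalue $\alpha$. These eigenvalues are distinct, which proves (2).
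\end{proof}

The ratio $\rho(\calN)/\dim\calN$ takes only finitely many values. Let $\nu$ be the least of them. Lemmas \ref{onto} and \ref{rho}, the latter applied to $\calM$, give
\[
0<\nu\le1.
\]

\begin{lemma}\label{zero}
If $0\ne P\in\calM_0$ and $T^{(n)}P=0$, then $\deg P\ge\nu n-c$.
\end{lemma}

\begin{proof}
We may assume $n>N$. Let $\calN'$ be the submodule generated by $P$ and let $m$ be its dimension. Then $P,DP,\dots,D^{m-1}P$ is a basis of $\calN'$. Let $\mathcal L\subset\calN'_0$ be the span of these elements over $\Q[t]$.

The dimension of $\calN'_0/\mathcal L$ over $\Q$ is the degree of the determinant that expresses the $D^iP$ in a basis of $\calN'_0$. This determinant divides every $m\times m$ minor of their coordinate matrix in $\calM_0$, and one of those minors is non-zero. Hence
\[
\dim_\Q\calN'_0/\mathcal L\le m(\deg P+c).
\]
Each $(D^iP)_a$ vanishes to order at least $n-N$ at $a$, so $T^{(n-N)}$ kills $\mathcal L$. By Lemma \ref{onto},
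\[
\dim_\Q\calN'_0/\mathcal L\ge(n-N)\rho(\calN')\ge(n-N)\nu m.
\]
Comparing the two bounds proves the lemma.
\end{proof}

\section{Proof of Theorem \ref{count}}\label{proof}

Fix a submodule $\calN$ that attains the minimum $\nu$. Write $\mu=\dim\calN$, $W=W(\calN)$ and $\rho=\rho(\calN)=\nu\mu$. Fix a $\Q$-basis of $W$. Fix also a $\Q[t]$-basis $P_1,\dots,P_\mu$ of $\calN_0$ with coordinates in $\Z[t]$.

By Lemma \ref{zero}, there is an integer $\delta=\nu n-O(1)$, with $\delta\le n$, such that $T^{(n)}$ is injective on the $\Q$-span of the elements
\begin{equation}\label{cols}
t^lP_i,\qquad 0\le l<\delta,\quad 1\le i\le\mu .
\end{equation}
Let $A$ be the matrix of this injection into $W^n$. It has rational entries, $\rho n$ rows and $\mu\delta=\rho n-O(1)$ columns. So it has a non-zero maximal minor $\mathcal D$. We shall bound $\mathcal D$ from below and from above.

\begin{lemma}\label{lower}
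The entries of $A$ have absolute value at most $cC^n$, and
\[
\log|\mathcal D|\ge-k\rho n^2\log3-O(n).
\]
\end{lemma}

\begin{proof}
Let $P$ be one of the elements \eqref{cols} and let $j<n$. Write $Y_{i,a}$ as $f_i(a)+(Y_{i,a}-f_i(a))$ and expand. This gives
\[
\pi_a(T_jP)=\sum_{b_1+\dots+b_s\le k}\gamma_{a,b}\,f_1(a)^{b_1}\cdots f_s(a)^{b_s},\qquad\gamma_{a,b}\in K_a.
\]
Each $\gamma_{a,b}$ is the coefficient of $u^j$ in a fixed integer combination of products. Each product consists of $t^l$ and at most $c$ of the series of Lemma \ref{eis}, and has level at most $k$. Hence $d_n^k\gamma_{a,b}$ is an algebraic integer. Since $l\le n$, all conjugates of $\gamma_{a,b}$ are at most $cC^n$ in absolute value.

The displayed formula defines a $\Q$-linear map $\bigoplus_{a,b}K_a\to\C^X$ that is independent of $n$. Compose it with a fixed $\Q$-linear projection of $\C^X$ onto $W$, and take coordinates in $W$. The resulting map to $\Q^\rho$ takes $(\gamma_{a,b})$ to the coordinates of $T_jP$. It sends tuples of algebraic integers to vectors with a bounded common denominator. It is also bounded with respect to the largest absolute value of a conjugate.

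So the entries of $A$ are at most $cC^n$ in absolute value and have a common denominator at most $c\,3^{kn}$. The bound for $\mathcal D$ follows.
\end{proof}

\begin{lemma}\label{upper}
We have
\[
\log|\mathcal D|\le-\frac{M^2n^2\log2}{4(k+1)}+C\rho n^2+O(n\log n).
\]
\end{lemma}

\begin{proof}
By Lemma \ref{onto}(2) we can complete the $\pi_a$ to a basis of $\Hom_\Q(W,\C)$. Let $A'$ be the matrix obtained from $A$ by using this basis as coordinates on each of the $n$ copies of $W$. Its entries are again at most $cC^n$.

We have $A=BA'$, where $B$ is block diagonal with $n$ copies of a fixed matrix. By the Cauchy--Binet formula and Hadamard's inequality, $|\mathcal D|$ is at most $e^{O(n)}$ times the largest absolute value of a maximal minor of $A'$. So it suffices to bound such a minor.

Call the rows $P\mapsto\pi_a(T_jP)$ of $A'$ \emph{analytic}. A maximal minor omits only $O(1)$ rows, so it contains $\tau=Mn-O(1)$ analytic rows.

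We now use the polynomial dependence of the flattening on $a$. For each $P$ in \eqref{cols},
\[
P_a=\sum_{m=0}^ka^m\phi_{P,m}(t),
\]
where the $\phi_{P,m}$ do not depend on $a$. They are holomorphic and bounded by $cC^n$ on the disc $|t-t_0|\le4\varrho$. By Cauchy's estimate,
\[
\phi_{P,m}(t)=\sum_{g\ge0}v_{m,g}(P)\Bigl(\frac{t-t_0}{4\varrho}\Bigr)^g,\qquad|v_{m,g}(P)|\le cC^n.
\]
On the circle $|t-\alpha|=\varrho$ we have $|t-t_0|/4\varrho\le1/2$. So, for $j<n$, the coefficient of $u^j$ in $((t-t_0)/4\varrho)^g$ is at most
\[
2^{-g}(|\kappa|^2/\varrho)^j\le2^{-g}C^n .
\]
Thus every analytic row has the form
\[
\sum_{m=0}^k\sum_{g\ge0}\beta_{m,g}\,v_{m,g},\qquad|\beta_{m,g}|\le cC^n2^{-g},
\]
and the row vectors $v_{m,g}$ are the same for all analytic rows.

Expand the minor by linearity in its analytic rows. A term vanishes unless its $\tau$ pairs $(m,g)$ are distinct. There are only $k+1$ choices of $m$, so in a non-zero term
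\[
\sum g\ \ge\ \sum_{i=0}^{\tau-1}\Bigl\lfloor\frac i{k+1}\Bigr\rfloor\ \ge\ \frac{M^2n^2}{2(k+1)}-O(n).
\]
Each term is at most $(\rho n)!\,(cC^n)^{2\rho n}\,2^{-\sum g}$ in absolute value. Split the last factor into two copies of $2^{-\frac12\sum g}$. Bound one copy by the inequality above. The other, summed over all choices of the pairs, is at most
\[
\Bigl((k+1)\sum_{g\ge0}2^{-g/2}\Bigr)^\tau=e^{O(n)}.
\]
This gives the lemma.
\end{proof}

Compare Lemmas \ref{lower} and \ref{upper}, divide by $n^2$, and let $n\to\infty$. All the constants $c$ disappear, leaving $M^2\le Ck^2\rho$. By Lemma \ref{rho} this gives
\[
M\le CQk^{d+2}.
\]
Theorem \ref{count} now follows from \eqref{k}.\qed

\section{The final version and volumes of rational simplices}

\begin{theorem}\label{main}
Let $f$ be a non-degenerate function of some weight on a bounded open interval $I$. Let $d\ge1$ and $\epsilon>0$. For all sufficiently large $Q$, and for every $\Q$-subspace $V\subset\C$ of dimension at most $d$, at most $\epsilon Q^2$ rational numbers $a\in I$ with denominator at most $Q$ satisfy $f(a)\in V$.
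\end{theorem}

\begin{proof}
An interval of length $\eta$ contains at most $\eta Q^2+Q$ such fractions. So we may replace $I$ by a compact subinterval $J$ of length less than $1$. Let $\mathcal A\subset J$ be the set to be counted, and let $\mathcal F$ be the set of fractions in $[0,1)$ with denominator at most $Q$. Then $|\mathcal F|\le Q^2$.

Put $s=7d+11$, so that the exponent in Theorem \ref{count} is $3/2$. Take $p_0$ as in Lemma \ref{dilate}. Fix a set $\mathcal P$ of more than $3s/\epsilon$ primes, each greater than both $p_0$ and $3/\epsilon$.

Multiplication by $p$ modulo $1$ permutes the elements of $\mathcal F$ whose denominator is prime to $p$. There are at most $Q^2/p$ other elements. So for each $p\in\mathcal P$, at least $|\mathcal A|-\epsilon Q^2/3$ elements $a\in\mathcal F$ have $pa\in\mathcal A+\Z$.

Let $\mathcal G$ be the set of $a\in\mathcal F$ for which this happens for at least $s$ primes of $\mathcal P$. Counting pairs $(a,p)$ gives
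\[
|\mathcal P|\bigl(|\mathcal A|-\epsilon Q^2/3\bigr)\le sQ^2+|\mathcal P|\,|\mathcal G|,
\]
and hence $|\mathcal A|\le\frac23\epsilon Q^2+|\mathcal G|$.

For $a\in\mathcal G$ there are distinct $p_1,\dots,p_s\in\mathcal P$ and integers $n_i$ with $p_ia-n_i\in J$ and $f(p_ia-n_i)\in V$ for all $i$. Only finitely many choices of the $p_i$ and $n_i$ can occur. For each choice, Lemma \ref{dilate} and Theorem \ref{count} bound the number of such $a$ by $O(Q^{3/2})$, independently of $V$. So $|\mathcal G|=O(Q^{3/2})$, and the theorem follows.
\end{proof}

\begin{theorem}\label{tetra}
Consider a family of spherical tetrahedra, or of compact hyperbolic tetrahedra, in which five dihedral angles are fixed elements of $\pi\Q$ and the sixth, $\theta$, ranges over an open interval. Suppose that the length $\ell$ of the edge with angle $\theta$ is not constant. Then for every finite-dimensional $\Q$-subspace $V\subset\C$, the volume lies outside $V$ for almost all rational $\theta/\pi$.
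\end{theorem}

\begin{proof}
Put $\theta=2\pi x$, so that $t=e^{i\theta}$. Density zero means the same for $x$ as for $\theta/\pi$. By Theorem \ref{main} it suffices to show that the volume is non-degenerate of weight $2$.

Number the faces so that $\theta$ is the angle between faces $1$ and $2$. The Gram matrix has diagonal entries $1$ and off-diagonal entries $-\cos\theta_{ij}$. Let $c_{ij}$ be its cofactors. The vertices are proportional to the basis dual to the face normals. So $\cos^2\ell$ in the spherical case, and $\cosh^2\ell$ in the hyperbolic case, equals
\[
F=\frac{c_{34}^2}{c_{33}c_{44}}.
\]
As polynomials in $\cos\theta$, the cofactors $c_{33}$ and $c_{44}$ have degree exactly $2$, and $c_{34}$ has degree at most $2$. Their coefficients are algebraic. Thus $F$ is a rational function of $\cos\theta$ that is finite at infinity. It is not constant, so it has a finite pole. As a function of $t$ it therefore has a pole at some $t_1\in\C^*$.

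Let $g=e^{2i\ell}$ in the spherical case and $g=e^{2\ell}$ in the hyperbolic case. Then
\[
g+g^{-1}+2=4F .
\]
So $g$ is algebraic over $\Q(t)$ and has a zero or a pole over $t_1$. Schl\"afli's formula \cite{M2} says that $d\vol/d\theta=\pm\ell/2$, with the sign of the curvature. Hence $\partial^2\vol$ is a non-zero algebraic constant times $\partial g/g$. Thus $\omega(\vol)$ is a non-zero multiple of $dg/g$, which has a non-zero residue over $t_1$.
\end{proof}

\begin{corollary}
For every $n\ge3$ there is a rational simplex in $S^n$ whose volume is an irrational multiple of the volume of $S^n$. The volumes of rational tetrahedra in $S^3$ span a $\Q$-vector space of infinite dimension.
\end{corollary}

\begin{proof}
Take $\theta_{12}=\theta$ and $\theta_{23}=\theta_{34}=\pi/3$, and let the other three angles be $\pi/2$. The Gram matrix is positive definite when $\cos^2\theta<2/3$, so these are then the angles of a spherical tetrahedron. We find
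\[
c_{33}=\sin^2\theta,\qquad c_{44}=\tfrac34-\cos^2\theta,\qquad c_{34}=\tfrac12\sin^2\theta,
\]
so
\[
\cos^2\ell=\frac{\sin^2\theta}{3-4\cos^2\theta}.
\]
This is not constant, and Theorem \ref{tetra} gives both statements for $n=3$.

For larger $n$, take the direct sum of the Gram matrix with an identity matrix of size $n-3$. This adds only right angles, and divides the fraction of the sphere that the simplex occupies by $2^{n-3}$.
\end{proof}

We finish with the Lobachevsky function.

\begin{theorem}\label{lob}
\begin{enumerate}
\item Fix $n\ge1$. Among the $n$-tuples $(a_1,\dots,a_n)$ of fractions in $(0,1)$ with denominators at most $Q$, the proportion for which
\[
1,\ \pi^2,\ \Lambda(\pi a_1),\ \dots,\ \Lambda(\pi a_n)
\]
are linearly independent over $\Q$ tends to $1$ as $Q\to\infty$.
\item Fix $d\ge1$ and $\epsilon>0$. For all but $O(Q^\epsilon)$ of the integers $q\le Q$, the numbers $\Lambda(\pi j/q)$, $j\in\Z$, span a space of dimension greater than $d$ over $\Q(e^{2\pi i/q})$, and hence over $\Q$.
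\end{enumerate}
\end{theorem}

\begin{proof}
By \eqref{lambda}, Theorem \ref{main} applies to $\Lambda(\pi x)$. For (1), choose the $a_i$ one at a time and let $V$ be the span of $1$, $\pi^2$ and the values already chosen. The bound in Theorem \ref{main} is uniform in $V$, so each step fails for a proportion of choices that tends to $0$.

For (2), take $s\ge d$ with $3(d+2)/(s+1-d)<\epsilon/2$. Choose primes $p_1,\dots,p_s$ as in Lemma \ref{dilate}, and a compact interval $J$ of positive length in $(0,1/\max p_i)$. Apply Theorem \ref{count} to the functions $\Lambda(\pi p_ix)$ on $J$.

If $q$ is exceptional, every fraction in $J$ with exact denominator $q$ is counted. For large $q$ there are at least $q^{1-\epsilon/2}$ of these, by inclusion and exclusion. So $O(Q^\epsilon)$ exceptional $q$ lie between $Q/2$ and $Q$. Summing over dyadic ranges proves (2).
\end{proof}

The same proof applies, for every $r\ge2$, to $\Li_r(t)-(-1)^r\Li_r(1/t)$ in place of $\Lambda(\pi x)$, since $\partial^r$ takes this function to $(1+t)/(1-t)$.

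\end{document}
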